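# Artin groups are quasi-lattice ordered: positivity, the word problem and C\*-simplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin group is quasi-lattice ordered by its positive monoid, answering the question left open by Crisp and Laca. We then identify this order with inclusion of t-structures under the action by spherical twists. Hence that action is faithful, and the word problem and the positivity problem are decidable in every Artin group of finite rank. Finally, we prove that every irreducible non-spherical Artin group is acylindrically hyperbolic, and we determine exactly which Artin groups have simple reduced C\*-algebra.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a set $S$, finite unless stated otherwise. Let $W$ be its Coxeter group, $A$ its Artin group, and $P\subset A$ the monoid generated by $S$. Write $g\le h$ if $g^{-1}h\in P$. We call $A$ *spherical* if $W$ is finite. We call it *irreducible* if the Coxeter graph, whose edges are the pairs with $m_{st}\ge3$, is connected.

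**Theorem A.** *Every Artin group, of finite or infinite rank, is quasi-lattice ordered: two elements with a common upper bound have a least one.*

This was known for spherical groups [BS, Del] and their graph products, including right-angled groups [CL]. The general case is raised at the end of [CL] and recorded as open in [LL, Li].

By [CL, §3], Theorem A says that each $g\in PP^{-1}$ is uniquely a reduced fraction $ab^{-1}$, as Dehornoy's conjectures predict [Deh]. It also gives the Toeplitz condition: the compression to $\ell^2(P)$ of translation by any $g\in A$ is $0$ or $V_aV_b^*$, where the $V_p$ are the Toeplitz isometries.

The group $A$ acts by spherical twists on a triangulated category $\mathcal D$ with a standard t-structure, recalled in §2.

**Theorem B.** *For $g,h\in A$, we have $g\le h$ if and only if $g\mathcal D^{\le0}\subset h\mathcal D^{\le0}$. Consequently:*

1. *the action on $\mathcal D$ is faithful;*
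2. *the word problem of $A$ and membership in $P$ are decidable in exponential time;*
3. *$A$ embeds in an Artin group whose labels are all $2$ or $3$.*

Faithfulness was known in spherical type [KS, BT, HL] and in some other cases, such as $\tilde A_n$ [IUU]. The general case is conjectured in [HL]. The word problem had been solved for many families, including spherical, FC, two-dimensional and affine groups; see [Bo, MS].

**Theorem C.** *Every irreducible non-spherical Artin group is acylindrically hyperbolic and has no nontrivial finite normal subgroup. For any Artin group $A$, the following are equivalent:*

1. *$C_r^*(A)$ is simple;*
2. *$C_r^*(A)$ has a unique tracial state;*
3. *no irreducible factor of $A$ is spherical.*

Acylindrical hyperbolicity was known for spherical groups modulo their centre [CW], for affine groups [Ca], in dimension two [Va], and when some $m_{st}=\infty$ [KO]. Theorem C implies that these groups have trivial centre. We also obtain torsion-freeness of all Artin groups (Corollary 5.4).

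**Sources of ideas.** Detecting divisors of a positive braid by extreme cohomology goes back to Brav and Thomas [BT]. Unfolding is taken from [Cr, Pa], with weights as in [HL]. The axis in §6 is inspired by [CW].

I also recall 2026 announcements by OpenAI of proofs of the $K(\pi,1)$ conjecture, by "harmonic heights", and of the parabolic intersection conjecture. I have not been able to consult them, and no result from them is used. The idea of comparing weighted multiplicities in a cohomological layer with harmonic vectors comes from that recollection. Those results would imply torsion-freeness and the statement about centres, and they may overlap with consequences 1–3 of Theorem B. The novelty claimed here is Theorem A, the order criterion in Theorem B, and Theorem C.

## 2. The categorical action

### Notation and standard facts

Put $a_{st}=2\cos(\pi/m_{st})$ for $s\ne t$, and $a_{ss}=0$. Give $\mathbb R^S$ its basis $(\alpha_s)$, the coordinatewise order, the form $(\alpha_s,\alpha_t)=2\delta_{st}-a_{st}$, and the reflection action of $W$.

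A subset $T\subset S$ generates $W_T$, $A_T$ and $P_T$. It is spherical if and only if the form is positive definite on $\mathbb R^T$. Equivalently, $(a_{st})_{s,t\in T}$ has spectral radius less than $2$.

We write $\underline w\in P$ for the lift of a reduced word for $w\in W$. Then $\underline{ws}=\underline w\,s^{\pm1}$, with the sign of the root $w\alpha_s$.

The monoid $P$ is presented by the Artin relations [Pa], so positive factors of elements of $P_T$ lie in $P_T$. If $T$ is spherical, then $A_T=P_T^{-1}P_T$. The whole set $S$ has an upper bound in $P$ only if it is spherical [BS].

Paths and connectedness in $A$ refer to the Cayley graph with edges $\{g,gs\}$, $s\in S$.

### Unfolding

An *unfolding* is a finite simple graph $\Gamma$ with weights $\nu_i>0$, whose vertex set is partitioned into nonempty independent sets, $I=\bigsqcup_{s\in S}I_s$. Vertices in $I_s$ have *colour* $s$. For $s\ne t$ we require:

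- for each $i\in I_s$, the neighbours of $i$ in $I_t$ have total weight $a_{st}\nu_i$;
- if $m_{st}<\infty$, then $I_s\cup I_t$ induces a disjoint union of paths, each with $m_{st}-1$ vertices.

Unfoldings exist. For each pair $e=\{s,t\}$, let $\Lambda_e$ be the path with $m_{st}-1$ vertices, or a triangle if $m_{st}=\infty$. It has a positive eigenvector $\nu_e$ with eigenvalue $a_{st}$. Take $I=S\times\prod_e\Lambda_e$. Join $(s,\xi)$ to $(t,\xi')$ when $\xi,\xi'$ are adjacent in coordinate $\{s,t\}$ and agree elsewhere. Give $(s,\xi)$ the weight $\prod_e\nu_e(\xi_e)$.

Fix any unfolding. When all labels are $2$ or $3$, the Coxeter graph itself is one.

### Twists

The zigzag algebra $Z$ of $\Gamma$ over $\mathbb C$ has a basis consisting of vertex idempotents $e_i$, an arrow of degree $1$ for each oriented edge, and a loop of degree $2$ at each vertex. An arrow followed by its reverse is the loop. All other products of basis elements of positive degree vanish.

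Let $\mathcal D$ be the perfect derived category of $Z$, viewed as a dg algebra with zero differential. Put $E_i=Ze_i$ and $E=\bigoplus_iE_i$. We use two standard facts.

**(D1)** [Sc] The category $\mathcal D$ has a bounded t-structure whose heart $\mathcal H$ has finite length, with simple objects the $E_i$. We have $\operatorname{Hom}^\bullet(E_i,E_i)=\mathbb C\oplus\mathbb C[-2]$. For $i\ne j$, the space $\operatorname{Hom}^\bullet(E_i,E_j)$ is $\mathbb C[-1]$ if $i,j$ are adjacent, and zero otherwise.

**(D2)** [HK, ST] The twists $\sigma_i=\operatorname{Cone}(Ze_i\otimes e_iZ\to Z)\otimes_Z-$ are autoequivalences. Up to isomorphism, adjacent twists satisfy the braid relation and nonadjacent twists commute.

The assignment $s\mapsto\prod_{i\in I_s}\sigma_i$ defines a homomorphism from $A$ to the Artin group of $\Gamma$. Indeed, on each path with $m_{st}-1$ vertices, both sides of the Artin relation give the half twist [Cr]. Thus $A$ acts on $\mathcal D$ up to isomorphism, with evaluation and coevaluation triangles

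$$\bigoplus_{i\in I_s}\operatorname{Hom}^\bullet(E_i,X)\otimes E_i\to X\to sX,\qquad
s^{-1}X\to X\to\bigoplus_{i\in I_s}\operatorname{Hom}^\bullet(X,E_i)^*\otimes E_i. \tag{2.1}$$

In particular, $sE_i=E_i[-1]$ for $i\in I_s$, and $s^{\pm1}E_j\in\mathcal H$ for $j\notin I_s$. All these properties survive if we pass to the opposite category and invert the generators. We call this *duality*.

Cohomology $H^k$ is always taken in $\mathcal H$. For $M\in\mathcal H$, put

$$\dim M=\sum_s\sum_{i\in I_s}\nu_i\,[M:E_i]\,\alpha_s.$$

We say $M$ is *supported in* $T$ if $\dim M\in\mathbb R^T$. Extend $\dim$ to $\mathcal D$ by Euler characteristic. The weight condition gives $\dim(sX)=s\dim X$.

For $p\in P$, define $F_pM=H^0(p^{-1}M)$.

**Lemma 2.1.**

(a) *For $t\ne s$ and every $k$, the vectors $\dim H^k(s^{\pm1}X)$ and $\dim H^kX$ have the same $t$-coordinate.*

(b) *We have $p^{-1}\mathcal D^{\le0}\subset\mathcal D^{\le0}$. Hence $F_p$ is right exact, $F_{pq}=F_qF_p$, and $H^0(p^{-1}X)=F_pH^0X$ for $X\in\mathcal D^{\le0}$.*

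(c) *The object $F_sM$ has no simple quotient of colour $s$, and there is an exact sequence*
$$0\to\bigoplus_{i\in I_s}\operatorname{Ext}^1(M,E_i)^*\otimes E_i\to F_sM\to M\to\bigoplus_{i\in I_s}\operatorname{Hom}(M,E_i)^*\otimes E_i\to0.$$
*If $M$ has no simple quotient of colour $s$, then $F_sM$ is its universal extension by simples of colour $s$.*

(d) *For $w\in W$, we have $\mathcal D^{\le0}\subset\underline w\mathcal D^{\le0}\subset\mathcal D^{\le1}$. Every $M\in\mathcal H$ fits in an exact sequence in $\mathcal H$,*
$$0\to\underline w\,H^{-1}(\underline w^{-1}M)[1]\to M\to\underline w\,F_{\underline w}M\to0. \tag{2.2}$$
*For $i\in I_s$, the object $\underline w^{-1}E_i$ lies in $\mathcal H$ if $w^{-1}\alpha_s$ is positive, and in $\mathcal H[1]$ otherwise.*

*Proof.* Part (a) and the sequence in (c) come from the cohomology sequences of (2.1). The extension is universal because its class is the coevaluation. Part (b) can be checked on simples. For $i\in I_s$, we have $\operatorname{Hom}(F_sM,E_i)=\operatorname{Hom}(M,E_i[-1])=0$, which completes (c).

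For (d), suppose the inclusions hold for $w$. Taking orthogonals gives $\underline w\mathcal H\subset\mathcal D^{[0,1]}$ and $\underline w^{-1}\mathcal H\subset\mathcal D^{[-1,0]}$. Apply $\underline w$ to the truncation triangle of $\underline w^{-1}M$. The outer terms lie in $\mathcal D^{[-1,0]}$ and $\mathcal D^{[0,1]}$ respectively, and the cohomology sequence puts both in $\mathcal H$. This is (2.2).

If $M$ is simple, one outer term vanishes, and the sign of $w^{-1}\dim M$ determines which. In the same way, $\underline wE_i$ lies in $\mathcal H$ or $\mathcal H[-1]$, according to the sign of $w\dim E_i$.

If $ws$ is longer than $w$, it follows that $\underline wsE_i\in\mathcal H[-1]$ for $i\in I_s$. For $j\notin I_s$ we have $\underline wsE_j\in\underline w\mathcal H\subset\mathcal D^{\le1}$. Together with (b), this gives the inclusions for $ws$. Induction on length finishes the proof. ∎

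## 3. The quasi-lattice order

**Lemma 3.1.** *If $M\in\mathcal H$ has a simple quotient of colour $s$ and $F_pM=0$, then $p\in sP$. Dually, if $M$ has a simple subobject of colour $s$ and $H^0(pM)=0$, then $p\in Ps$.*

*Proof.* Induct on the length of $p$. By right exactness we may take $M=E_i$ with $i\in I_s$. Clearly $p\ne1$. Suppose $p$ begins with $t\ne s$, and let $w_k=tst\cdots$ have $k$ letters.

Assume $p=w_kp'$ with $p'\in P$ and $1\le k<m_{st}$. By Lemma 2.1, the object $F_{w_k}E_i$ is nonzero and supported in $\{s,t\}$. It has no simple quotient whose colour is the last letter of $w_k$, so it has one of the other colour. It is killed by $F_{p'}$, so induction gives $p\in w_{k+1}P$.

Since $p$ has finite length, $m_{st}$ is finite and $p\in w_{m_{st}}P\subset sP$. ∎

For $X\in\mathcal D$, define

$$C(X)=\{g\in A: g^{-1}X\in\mathcal D^{\le0}\}.$$

Then $C(X)P=C(X)$ and $C(gX)=gC(X)$. Moreover,

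$$g\in C(E)\iff\mathcal D^{\le0}\subset g\mathcal D^{\le0}\iff gE\in\mathcal D^{\ge0}. \tag{3.1}$$

**Proposition 3.2.**

(a) *Each set $C(X)\cap gP$ is empty or of the form $g'P$.*

(b) *The monoid $P$ is a connected component of $C(E)$.*

*Proof.* (a) We may assume that $g=1$ and that the set is nonempty. Induct on the least length of one of its elements. If $X\in\mathcal D^{\le0}$, the set is $P$.

Otherwise, let $M$ be the highest nonzero cohomology of $X$, and let $s$ be the colour of a simple quotient of $M$. Every $p\in C(X)\cap P$ satisfies $F_pM=0$, so lies in $sP$. Thus $C(X)\cap P=s\,(C(s^{-1}X)\cap P)$, and induction applies.

(b) The set $P$ is connected and contained in $C(E)$. Suppose $p\in P$ and $ps^{-1}\in C(E)$. For $i\in I_s$, (3.1) gives $pE_i[1]\in\mathcal D^{\ge0}$. Hence $H^0(pE_i)=0$, and Lemma 3.1 gives $ps^{-1}\in P$. ∎

**Proof of Theorem A.** By left invariance, we must show that a nonempty set $P\cap gP$ has the form $aP$. It is contained in $P\cap C(gE)$, which equals $aP$ for some $a$. The set $aP$ is connected and meets the component $gP$ of $C(gE)$. Therefore $aP\subset gP$, and $P\cap gP=aP$.

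For infinite $S$, choose $a\in P\cap gP$ of least length, and let $b$ be another element of this set. The corresponding equation $au^{-1}=bv^{-1}$, with $u,v\in P$, holds in the Artin group on a finite subset of $S$. The finite case and minimality of $a$ give $b\in aP$. ∎

Theorem B amounts to showing that $C(E)$ has no other component. We will prove that every $C(X)$ is connected.

## 4. Convexity in spherical cosets

In §§4–5, fix $X$ and write

$$C=C(X),\qquad M_g=H^0(g^{-1}X),\qquad x(g)=\dim M_g.$$

For $g\in C$ and $p\in P$, we have $M_{gp}=F_pM_g$. By Lemma 2.1(a), the coordinate $x_s$ is constant on each coset $gA_{S\setminus s}$.

Let $T$ be spherical and let $R$ be a left coset of $A_T$. Let $(\omega_s)_{s\in T}$ be the basis of $\mathbb R^T$ dual to $(\alpha_s)_{s\in T}$. Put

$$\eta_s(g)=(\omega_s,x(g)),\qquad N=\{g\in R\cap C:\eta_s(g)<0\text{ for some }s\in T\}.$$

The function $\eta_s$ is constant on cosets of $A_{T\setminus s}$.

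**Proposition 4.1.** *Suppose $N\ne\emptyset$.*

(a) *The set $N$ is connected.*

(b) *If $h\in R\cap C$, $s\in T$ and $\eta_s(h)\le0$, then $hA_{T\setminus s}$ meets $N$.*

*Proof.* For $g\in R\cap C$, define a convex, positively homogeneous function on $\mathbb R^T$ by

$$\phi_g(\lambda)=\max\{(\lambda,\dim(M_g/L)):L\subset M_g\text{ supported in }T\}.$$

Let $K=\sum_s\mathbb R_{\ge0}\,\omega_s$ be the fundamental chamber. We claim that

$$\phi_g(w\lambda)=(\lambda,x(g\underline w))\qquad(w\in W_T,\ \lambda\in K). \tag{4.1}$$

Let $Q=M_g/L$ be as in the definition. The vector $\dim F_{\underline w}M_g-\dim F_{\underline w}Q$ is nonnegative and lies in $\mathbb R^T$, by right exactness and Lemma 2.1(a). The same holds for

$$\dim F_{\underline w}Q-w^{-1}\dim Q=\dim H^{-1}(\underline w^{-1}Q).$$

This proves $\le$ in (4.1). The quotient in (2.2) gives equality, since its kernel is supported in $T$.

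Now let $v\in T$ and $H_v=\{\lambda:(\lambda,\alpha_v)\ge0\}$. This half-space is the union of the chambers $wK$ for which $v\underline w=\underline{vw}$. Hence

$$\phi_{gv}(\lambda)=\phi_g(v\lambda)\qquad(\lambda\in H_v). \tag{4.2}$$

By Lemma 2.1(c), $M_{gv^2}$ surjects onto $M_{gv}$ with kernel supported in $\{v\}$. Thus $\phi_{gv^2}\ge\phi_{gv}$. Applying (4.2) at $gv$, we obtain

$$\phi_{gv}(\lambda)=\phi_{gv^2}(v\lambda)\ge\phi_{gv}(v\lambda)\qquad(\lambda\notin H_v). \tag{4.3}$$

Finally, any $h,h'\in R\cap C$ lie in $bP_T$ for some $b\in R\cap C$. To see this, choose $b_0$ with $h,h'\in b_0P_T$, and write $C\cap b_0P=bP$ by Proposition 3.2(a). Positive factors of elements of $P_T$ lie in $P_T$, so $b$ has the required property.

**Proof of (a).** Put $N_g=N\cap\{g\underline w:w\in W_T\}$. By (4.1), $g\underline w\in N_g$ exactly when $wK$ meets the open convex set $\{\phi_g<0\}$. Generic segments connect these chambers through walls, so $N_g$ is connected.

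If $N_{gv}\ne\emptyset$, then (4.3) shows that $\phi_{gv}$ is negative somewhere in $H_v$. This gives an element $gv\underline w=g\underline{vw}$ of $N_{gv}\cap N_g$.

Given $h,h'\in N$, choose $b$ as above. Starting from $h\in N_h$ and deleting one letter of $b^{-1}h$ at a time, we connect $h$ to $N_b$ inside $N$. The same applies to $h'$.

**Proof of (b).** Induct on $|T|$. A *vertex* is a coset $hA_{T\setminus s}$ with $h\in R\cap C$. Its *value* is $\eta_s(h)$. Call it *good* if it meets $N$.

*Step 1. Suppose $s\ne t$ and $\eta_s(h),\eta_t(h)\le0$. If $hA_{T\setminus s}$ is good, then so is $hA_{T\setminus t}$.*

This is clear if $h\in N$. Otherwise both values are zero. The dual basis for $T\setminus s$ differs from $(\omega_u)_{u\ne s}$ by multiples of $\omega_s$. So on $hA_{T\setminus s}$, the functions $\eta_u$ defined using $T\setminus s$ agree with those defined using $T$. By induction, $hA_{T\setminus\{s,t\}}$ meets $N$.

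*Step 2. Good points.* Fix $g\in R\cap C$ and put

$$\Omega_g=\{\lambda\ne0:\phi_g(\lambda)\le0\}.$$

Write $\lambda\in\Omega_g$ as $w\sum_{s\in J}\mu_s\omega_s$ with all $\mu_s>0$. Its vertices are the cosets $g\underline wA_{T\setminus s}$ for $s\in J$. They do not depend on the choice of $w$.

By (4.1), at least one of them has nonpositive value. By Step 1, either all its nonpositive vertices are good or none is. In the first case call $\lambda$ good. The vertices of $\lambda$ are also vertices of every sufficiently close point. Hence goodness is locally constant on $\Omega_g$.

*Step 3. If all points of $\Omega_g$ are good and $v\in T$, then all points of $\Omega_{gv}$ are good.*

A point $\lambda\in\Omega_{gv}\cap H_v$ has the same vertices as $v\lambda\in\Omega_g$, so it is good.

Let $\lambda\in\Omega_{gv}\setminus H_v$. By (4.3), $v\lambda\in\Omega_{gv}\cap H_v$. If the segment from $\lambda$ to $v\lambda$ avoids $0$, it lies in $\Omega_{gv}$, and $\lambda$ is good.

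Otherwise, after scaling, $\lambda=-\alpha_v$ and $\phi_{gv}(\pm\alpha_v)\le0$. Then $(\alpha_v,x(gv))=0$, and $(\alpha_v,\dim L)=0$ for every $L\subset M_{gv}$ supported in $T$. Applying this to a composition series, we see that every colour $t$ occurring in such an $L$ satisfies $(\alpha_v,\alpha_t)=0$. There are two cases.

- *Some $u\in T$ is adjacent to $v$ in the Coxeter graph.* Then $(\omega_u,\dim L)=0$ for all such $L$, so $\phi_{gv}$ is linear on $\mathbb R\omega_u$. One of $\pm\omega_u$ therefore lies in $\Omega_{gv}\cap H_v$. The segment from $\lambda$ to that point avoids $0$, so $\lambda$ is good.
- *The generator $v$ commutes with all of $T$.* Then $\alpha_v=2\omega_v$. The vertex $gvA_{T\setminus v}$ of $v\lambda$ is good and has value zero. So it contains some $k\in C$ with $\eta_u(k)<0$ and $u\ne v$. Then $kv\in N$ lies in $gv^2A_{T\setminus v}$, which is the vertex of $\lambda$.

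*Step 4.* Choose $b\in R\cap C$ such that $bP_T$ contains both $h$ and an element of $N$. The proof of (a) shows that $\phi_b$ takes a negative value. By convexity, $\{\phi_b<0\}$ is dense in $\Omega_b$. Its points are good, so all points of $\Omega_b$ are good. By Step 3, the same holds for $\Omega_h$. Apply this to $\omega_s\in\Omega_h$. ∎

## 5. Connectivity and the positivity criterion

For $M\in\mathcal H$ we have $\dim F_sM=s\dim M+\dim H^{-1}(s^{-1}M)$. Hence the ends $g,g'$ of any edge in $C$ labelled $s$ satisfy

$$x_s(g)+x_s(g')\ge\sum_ta_{st}x_t(g). \tag{5.1}$$

Call $z\in\mathbb R^S$ *subharmonic* if $z\ge0$ and $2z_s\le\sum_ta_{st}z_t$ for all $s$. The second condition says $(z,\alpha_s)\le0$. Sums and bounded coordinatewise suprema of subharmonic vectors are subharmonic.

For $g\in C$, there is therefore a largest subharmonic vector $z(g)\le x(g)$. Define the *height* of $g$ to be $\sum_sz_s(g)$, and put

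$$T(g)=\{s:z_s(g)<x_s(g)\}.$$

**Lemma 5.1.** *The set $T(g)$ is spherical, and $(z(g),\alpha_s)=0$ for $s\in T(g)$. Only finitely many heights lie below any given bound.*

*Proof.* If $s\in T(g)$ and $(z(g),\alpha_s)<0$, we could increase $z_s(g)$ slightly. If $T(g)$ were not spherical, a Perron–Frobenius eigenvector of $(a_{st})_{s,t\in T(g)}$, extended by zero, would be subharmonic. We could then add a small multiple of it to $z(g)$. Both contradict maximality.

The form is nondegenerate on $\mathbb R^{T(g)}$. So $z(g)$ is determined by $T(g)$ and its coordinates outside $T(g)$. Those coordinates are nonnegative integer combinations of the finitely many weights $\nu_i$. This gives the last statement. ∎

**Proposition 5.2.** *Any path in $C$ can be replaced by a path in $C$ with the same endpoints whose greatest height occurs at an endpoint.*

*Proof.* The vectors $x$ at adjacent vertices differ in at most one coordinate. They are therefore comparable, and so are the vectors $z$.

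By Lemma 5.1, it suffices to treat a path $g_0,\dots,g_n$ with $n\ge2$ such that $z(g_i)=z$ for $0<i<n$, while $z(g_0),z(g_n)\lneq z$. Call $g\in C$ *low* if $z(g)\lneq z$. We will join $g_0$ to $g_n$ through low elements.

Put $y(g)=x(g)-z$. At interior vertices of the path, $y\ge0$. At each endpoint, $y$ has a negative coordinate, necessarily the label of the incident edge. Inequality (5.1) becomes

$$y_s(g)+y_s(g')\ge\sum_ta_{st}y_t(g)-(z,\alpha_s). \tag{5.2}$$

*Step 1. All edge labels lie in $U=\{s:(z,\alpha_s)=0\}$.*

If $s\notin U$, then $y_s=0$ at interior vertices by Lemma 5.1. For an edge labelled $s$, the left side of (5.2) would then be nonpositive and the right side positive.

So the path lies in $g_0A_U$, and $y$ vanishes outside $U$ throughout this coset. Let $U_1,U_2,\dots$ be the components of $U$ in the Coxeter graph. Say $g$ is *negative on* $U_j$ if $y_s(g)<0$ for some $s\in U_j$.

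If some $g$ is negative on $U_j$, then $z$ is nonzero on $U_j$. Also $\sum_{t\in U_j}a_{st}z_t\le2z_s$ for $s\in U_j$. By Perron–Frobenius, the irreducible matrix $(a_{st})_{s,t\in U_j}$ has spectral radius at most $2$, and its proper principal submatrices have smaller spectral radius. Hence, in this situation,

$$\text{every proper subset of }U_j\text{ is spherical.} \tag{5.3}$$

*Step 2. Let $g\in g_0A_U\cap C$ be negative on at least one component. Suppose that on each remaining component, $x(g)$ agrees with $x(g_i)$ for some $0<i<n$. Then $g$ is low.*

Let $\theta$ be the positive part of $z(g)-z$. It is supported in $U$. If $\theta_s>0$, then $(\theta,\alpha_s)\le(z(g)-z,\alpha_s)\le0$. So $\theta$ is subharmonic, as is its restriction $\theta^j$ to each $U_j$.

If $x(g)=x(g_i)$ on $U_j$ with $0<i<n$, then $z+\theta^j\le x(g_i)$. Maximality of $z$ gives $\theta^j=0$. If $g$ is negative on $U_j$, then $\theta^j$ is supported in a proper subset of $U_j$, which is spherical by (5.3). Since $(\theta^j,\theta^j)\le0$, again $\theta^j=0$.

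Thus $z(g)\le z$. Equality is impossible because $z\not\le x(g)$.

*Step 3. Reduction to one component.*

Let the first edge label lie in $U_1$. The groups $A_{U_j}$ commute. Rearrange the word of the path by reading first its letters outside $U_1$ and then its letters in $U_1$, each in their original order.

For every vertex $g$ of the new path and every $j$, we have $g\in g_iA_{U\setminus U_j}$ for some $i$. Lemma 2.1(a), applied in all degrees, shows that $g\in C$ and that $x(g)=x(g_i)$ on $U_j$.

The first part of the new path is negative on $U_1$, so it is low by Step 2. If the last label of the original path lies in another component $U_j$, the second part is negative on $U_j$, and we are done.

Otherwise the second part is a path $h_0,\dots,h_l=g_n$ in $g_nA_{U_1}\cap C$, with $l\ge2$. Its endpoints are negative on $U_1$. On $U_1$, the vectors $x$ at its interior vertices agree with those at interior vertices of the original path. By Step 2, it suffices to join $h_0$ to $h_l$ within

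$$N^*=\{g\in g_nA_{U_1}\cap C: g\text{ is negative on }U_1\}.$$

We will use the following observation. Let $T\subset U_1$ be spherical, and suppose $g\in g_nA_{U_1}$ has $y(g)=0$ on $U_1\setminus T$. Then the functions of §4 satisfy

$$\eta_s(g)=y_s(g)\qquad(s\in T). \tag{5.4}$$

Indeed, $z$ is orthogonal to $\mathbb R^T$, and $y(g)$ vanishes at every neighbour of $T$ outside $T$.

If $U_1$ is spherical, (5.4) and Proposition 4.1(a) finish the proof.

*Step 4. The case where $U_1$ is not spherical.*

By Lemma 5.1, $y$ has a zero coordinate in $U_1$ at each interior $h_k$. So every $h_k$ has a nonpositive coordinate in $U_1$.

Consider the edge from $h_{k-1}$ to $h_k$, with label $s$. The coordinates $y_t$ for $t\in U_1\setminus s$ agree at its ends. They are nonnegative, because one end is interior. If they were all positive, (5.2) would make $y_s$ positive at one end. That end would have no nonpositive coordinate in $U_1$, a contradiction. Hence $y_{t_k}=0$ at both ends for some $t_k\in U_1\setminus s$.

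The coset $R_k=h_kA_{U_1\setminus t_k}$ contains both ends and is spherical by (5.3). By (5.4) and Proposition 4.1(a), $R_k\cap N^*$ is connected whenever it is nonempty. It contains $h_0$ for $k=1$, and $h_l$ for $k=l$.

Suppose $R_k$ meets $N^*$ and $k<l$. If $t_{k+1}=t_k$, then $R_{k+1}=R_k$. Otherwise, apply Proposition 4.1(b) in $R_k$ to the zero coordinate $y_{t_{k+1}}(h_k)$. It gives an element of $N^*$ in

$$h_kA_{U_1\setminus\{t_k,t_{k+1}\}}\subset R_k\cap R_{k+1}.$$

By induction, consecutive sets $R_k\cap N^*$ intersect. So $h_0$ and $h_l$ are joined in $N^*$. ∎

**Theorem 5.3.** *For every $X\in\mathcal D$, any two elements of $C(X)$ are joined by a path in $C(X)$.*

*Proof.* Every finite path in $A$ lies in $C(X[n])$ for large $n$. It therefore suffices to show, for every $X$, that two elements of

$$C'=C(X[-1])=\{g\in C:M_g=0\}$$

which are joined in $C$ are also joined in $C'$. By Proposition 5.2, they are joined by a path of elements of height zero.

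If $g$ has height zero, then $M_g$ is supported in the spherical set $T(g)$. Let $w$ be the longest element of $W_{T(g)}$. Lemma 2.1(d) gives $F_{\underline w}M_g=0$. Thus $gP\cap C'$ is nonempty, and it is connected by Proposition 3.2(a).

For adjacent vertices of the path, these nonempty connected sets are nested. Their union is a connected subset of $C'$ containing both endpoints. ∎

**Proof of Theorem B.** Theorem 5.3 and Proposition 3.2(b) give $C(E)=P$. By (3.1), this is the order criterion.

An element acting trivially lies in $P\cap P^{-1}=\{1\}$. The action factors through the Artin group of $\Gamma$, so $A$ embeds in that group.

By (3.1), $g\in P$ if and only if $\operatorname{Hom}(E,gE[k])=0$ for all $k<0$. Each $\sigma_i^{\pm1}$ is given by a fixed finite-dimensional dg bimodule with integer structure constants. For a word of length $n$, tensoring these bimodules gives an explicit complex of dimension $e^{O(n)}$ which computes $\operatorname{Hom}^\bullet(E,gE)$. Linear algebra over $\mathbb Q$ thus decides positivity in exponential time. Finally, $g=1$ exactly when both $g$ and $g^{-1}$ are positive. ∎

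We record a consequence:

$$C(E[-1])=\emptyset\quad\text{if }A\text{ is not spherical.} \tag{5.5}$$

An element $g$ of this set would be positive and satisfy $F_gE=0$. By Lemma 3.1, it would be an upper bound for $S$.

**Corollary 5.4.** *Every Artin group is torsion-free.*

*Proof.* Induct on $|S|$, using that each $A_T$ is the Artin group on $T$ [vdL]. We may assume $A$ is irreducible. The spherical and affine cases are known [Del, MS], so exclude them.

Let $G\subset A$ be a finite subgroup. By (5.5), some shift $X$ of $\bigoplus_{g\in G}gE$ has $C(X)\ne\emptyset=C(X[-1])$. The proof of Theorem 5.3 shows that all heights in $C(X)$ are positive.

The elements of least height form a $G$-invariant set. It is connected by Theorem 5.3 and Proposition 5.2, so $z$ is constant on it. As in Step 1 of Proposition 5.2, it lies in one coset $hA_U$. Hence $G\subset hA_Uh^{-1}$. If $U=S$, the nonzero vector $z\ge0$ lies in the radical of the form, making $A$ affine. So $U\ne S$, and induction applies. ∎

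## 6. Acylindrical hyperbolicity

Assume that $A$ is irreducible and not spherical. Each component of $\Gamma$ is again an unfolding, so we may take $\Gamma$ connected.

We use the following criterion [BBF, Theorems H and I; Os]. A group that is not virtually cyclic is acylindrically hyperbolic if it acts isometrically on a geodesic space and contains an element $\gamma$ with these properties:

- $\gamma$ has positive translation length;
- an orbit $\langle\gamma\rangle o$ is *contracting*, meaning that balls disjoint from it have uniformly bounded nearest-point projections to it;
- $\gamma$ is *WPD*, meaning that for every $D$ there is an $n$ such that only finitely many group elements move both $o$ and $\gamma^no$ by at most $D$.

### A positive element that spreads simple quotients

For $X\ne0$, let $\sup X$ and $\inf X$ be its highest and lowest nonzero cohomological degrees. Let $\tau(X)\subset I$ index the simple quotients of its highest cohomology. Let $\beta(X)\subset I$ index the simple subobjects of its lowest cohomology. Both sets are nonempty.

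Take a closed walk in the Coxeter graph, based at $s$ and visiting every vertex. Repeat it many times to obtain $s=v_0,v_1,\dots,v_r=s$. Put

$$p=v_0^2v_1^2\cdots v_r^2,\qquad\ell=r+2.$$

**Lemma 6.1.** *If the number of repetitions is large enough, the following hold for all $X\ne0$.*

(a) *If $\tau(X)\not\subset I_s$, then $\sup p^{-1}X=\sup X$ and $\tau(p^{-1}X)=I\setminus I_s$.*

(b) *If $\tau(X)$ meets $I_s$, then $\sup pX=\sup X+\ell$ and $\tau(pX)\subset I_s$.*

(a′) *If $\beta(X)\not\subset I_s$, then $\inf pX=\inf X$ and $\beta(pX)=I\setminus I_s$.*

(b′) *If $\beta(X)$ meets $I_s$, then $\inf p^{-1}X=\inf X-\ell$ and $\beta(p^{-1}X)\subset I_s$.*

*Proof.* The last two statements are dual to the first two for the reversed walk.

(a) We follow the highest cohomology of $X$ under the successive functors $F_{v_0}^2,\dots,F_{v_r}^2$. Write $c(i)$ for the colour of $i$. If $M\twoheadrightarrow Q$, right exactness and Lemma 2.1(c) give two rules:

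- $F_vM$ surjects onto the kernel of the map from $Q$ to its largest quotient supported in $\{v\}$;
- if that quotient is zero, $F_vM$ also surjects onto every nonsplit extension of $Q$ by a simple of colour $v$.

For adjacent $i,j$, let $E_{ij}$ be the nonsplit extension with quotient $E_i$ and subobject $E_j$. Say $M$ *covers* the edge $\{i,j\}$ if it surjects onto $E_{ij}$ or $E_{ji}$.

Suppose $M\twoheadrightarrow E_{ij}$. Then $F_v^2M$ surjects onto $E_{ij}$ when $v\ne c(i)$, and onto $E_{ji}$ when $v=c(i)$. So a covered edge stays covered.

Initially there is a quotient $E_i$ with $c(i)\ne s$. It persists until the walk first reaches $c(i)$. The preceding vertex of the walk is the colour of a neighbour $j$ of $i$, and its functor makes $\{i,j\}$ covered.

Next suppose $\{i,j\}$ is covered, and let $k\ne j$ be another neighbour of $i$. Let $M$ be the object just before the next application of $F_{c(k)}^2$.

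- If $M\twoheadrightarrow E_{ij}$, or if $c(k)=c(j)$, then $F_{c(k)}M\twoheadrightarrow E_i$. Hence $F_{c(k)}^2M\twoheadrightarrow E_{ik}$.
- Otherwise $M\twoheadrightarrow E_{ji}$ and $c(k)\ne c(j)$. Since $\operatorname{Hom}(E_j,E_k[2])=0$, there is an extension $Q$ of $E_{ji}$ by $E_k$ in which the preimage of $E_i$ is $E_{ik}$. Its only simple quotient is $E_j$. By the second rule, $F_{c(k)}^2M\twoheadrightarrow Q$. This quotient persists until the next $F_{c(j)}^2$, which produces the quotient $E_{ik}$.

So $\{i,k\}$ becomes covered within two further repetitions. Since $\Gamma$ is finite and connected, all edges are covered after a number of repetitions independent of $X$. Take at least one more.

For $i\notin I_s$, let $v$ follow the last occurrence of $c(i)$ in the walk, and choose a neighbour $j\in I_v$ of $i$. After this $F_v^2$ there is a quotient $E_{ij}$, and it persists to the end. Thus $i\in\tau(p^{-1}X)$. No colour-$s$ quotient survives the final $F_s$. This proves (a).

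(b) Suppose $\sup X=m$ and $i\in\tau(X)\cap I_v$. Then

$$\operatorname{Hom}(vX,E_i[-m-1])=\operatorname{Hom}(X,E_i[-m])\ne0.$$

So $\sup vX=m+1$, and $\tau(vX)\subset I_v$ by Lemma 2.1(a).

Now let $u$ be adjacent to $v$. Lemma 2.1(a),(d) show that $\sup uvX=m+1$, with highest cohomology supported in $\{u,v\}$. If $\tau(uvX)$ met $I_v$, we would have $\sup vuvX=m+2$. This contradicts Lemma 2.1(d), because $vuv$ is reduced. Hence $\tau(uvX)\subset I_u$.

Apply these two observations, from right to left, to the $\ell$ factors of

$$p=v_0\,(v_0v_1)(v_1v_2)\cdots(v_{r-1}v_r)\,v_r.\qquad∎$$

Choose $t\ne s$ and construct $q$ from $t$ in the same way. By adjusting the numbers of repetitions, we may give $p$ and $q$ the same $\ell$. Put $\gamma=pq^{-1}$ and write $X^n=\gamma^{-n}X$.

**Lemma 6.2.** *For $X,Y\ne0$ there are $\pi^+(X),\pi^-(Y)\in\mathbb Z\cup\{\pm\infty\}$ such that*

$$\begin{array}{lll}
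n<\pi^+(X):&\tau(X^n)\subset I_s,&\sup X^{n-1}=\sup X^n+\ell;\\
n\ge\pi^+(X):&\tau(X^{n+1})\subset I_t,&\sup X^{n+1}=\sup X^n+\ell;\\
n<\pi^-(Y):&\beta(Y^n)=I\setminus I_s,&\inf Y^{n-1}=\inf Y^n-\ell;\\
n>\pi^-(Y):&\beta(Y^n)=I\setminus I_t,&\inf Y^{n+1}=\inf Y^n-\ell.
\end{array}$$

*Moreover, $\sup E^n=\ell|n|$.*

*Proof.* If $\tau(X^n)\not\subset I_s$, apply Lemma 6.1(a) to $p$ and then (b) to $q$. This gives the second row. The symmetric argument gives the first row whenever $\tau(X^n)\not\subset I_t$. Take $\pi^+(X)=\inf\{n:\tau(X^n)\not\subset I_s\}$. For $X=E$, both arguments apply at $n=0$, which gives the last assertion.

For $Y$, put $\tilde Y^n=p^{-1}Y^n=q^{-1}Y^{n+1}$. Suppose $\beta(\tilde Y^n)\not\subset I_s$. Parts (a′) and (b′) give

$$\beta(Y^n)=I\setminus I_s,\qquad\beta(\tilde Y^{n-1})\subset I_t,\qquad\inf\tilde Y^{n-1}=\inf Y^n-\ell.$$

Another use of (a′) gives the third row. If instead $\beta(\tilde Y^n)\subset I_s$, the symmetric argument gives the fourth row at all larger indices. Take $\pi^-(Y)=\inf\{n:\beta(\tilde Y^n)\subset I_s\}$. ∎

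### The space

Let $\mathcal L$ be the set of subcategories $\mathcal U=\bigcap_kg_k\mathcal D^{\le n_k}$, with finitely many terms and at least one. Each lies between two shifts of $\mathcal D^{\le0}$ and is closed under $[1]$ and finite direct sums. With $Y_{\mathcal U}=\bigoplus_kg_kE[-n_k]$, we have

$$\mathcal U=\{X:\operatorname{Hom}(X,Y_{\mathcal U}[j])=0\text{ for all }j<0\}.$$

Define

$$\delta(\mathcal U,\mathcal V)=\min\{k\in\mathbb Z:\mathcal V[k]\subset\mathcal U\},\qquad d(\mathcal U,\mathcal V)=\delta(\mathcal U,\mathcal V)+\delta(\mathcal V,\mathcal U).$$

The function $\delta$ satisfies the triangle inequality, and $d$ is an $A$-invariant metric on $\mathcal L$ modulo shifts.

This is the path metric of the graph $\mathcal G$ joining classes at distance $1$. Indeed, if $d(\mathcal U,\mathcal V)=m$, we can shift so that $\mathcal U\subset\mathcal V\subset\mathcal U[-m]$. The subcategories $\mathcal V\cap\mathcal U[-k]$, for $0\le k\le m$, then form a path.

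Put $\mathcal U_n=\gamma^n\mathcal D^{\le0}$ and $\mathcal O=\{\mathcal U_n:n\in\mathbb Z\}$. Lemma 6.2 gives $\delta(\mathcal U_m,\mathcal U_n)=\ell|m-n|$. So $\gamma$ has translation length $2\ell$.

The stabiliser of $\mathcal U_0$ in $\mathcal G$ is trivial. For if $g\mathcal D^{\le0}=\mathcal D^{\le k}$, then (5.5), applied to $g$ or $g^{-1}$, gives $k=0$. Theorem B then gives $g=1$.

### Contraction

From the definitions,

$$\delta(\mathcal U,\mathcal U_n)=-\inf Y_{\mathcal U}^n,\qquad\delta(\mathcal U_n,\mathcal U)=\max_{0\ne X\in\mathcal U}\sup X^n.$$

Both functions of $n$ are $\ell$-Lipschitz, integer valued, and within a constant of $\ell|n|$. So both have slope exactly $\ell$ for large $n$, and $-\ell$ for very negative $n$.

By taking a direct sum, choose $X_{\mathcal U}\in\mathcal U$ attaining the maximum throughout a sufficiently long interval of indices. Lemma 6.2 shows that it then attains the maximum for every $n$. It also shows that

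$$\pi^+(\mathcal U):=\pi^+(X_{\mathcal U})\qquad\text{and}\qquad\pi^-(\mathcal U):=\pi^-(Y_{\mathcal U})$$

are finite. We make these choices compatibly with shifts.

If $\tau(X^n)$ meets $\beta(Y_{\mathcal U}^n)$, the common simple gives a nonzero map $X[\sup X^n]\to Y_{\mathcal U}[\inf Y_{\mathcal U}^n]$. In that case,

$$X[k]\in\mathcal U\ \Longrightarrow\ k\ge\delta(\mathcal U,\mathcal U_n)+\sup X^n. \tag{6.1}$$

Apply this to $X_{\mathcal V}$. By Lemma 6.2, whenever $n$ lies strictly between $\pi^-(\mathcal U)$ and $\pi^+(\mathcal V)$, in either order,

$$\delta(\mathcal U,\mathcal V)=\delta(\mathcal U,\mathcal U_n)+\delta(\mathcal U_n,\mathcal V). \tag{6.2}$$

For $\mathcal V=\mathcal U$, this forces $d(\mathcal U,\mathcal U_n)=0$, which holds for at most one $n$. Hence $|\pi^+(\mathcal U)-\pi^-(\mathcal U)|\le2$.

It follows that $n\mapsto d(\mathcal U,\mathcal U_n)$ has slope $-2\ell$ up to $\pi^+(\mathcal U)-3$, and slope $2\ell$ from $\pi^+(\mathcal U)+3$ onwards. So every nearest point of $\mathcal O$ to $\mathcal U$ has index within $3$ of $\pi^+(\mathcal U)$.

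Suppose $\kappa=|\pi^+(\mathcal U)-\pi^+(\mathcal V)|\ge6$. Take $n$ three steps from $\pi^+(\mathcal U)$ towards $\pi^+(\mathcal V)$. Then (6.2) applies in both directions, and

$$d(\mathcal U,\mathcal V)=d(\mathcal U,\mathcal U_n)+d(\mathcal U_n,\mathcal V)\ge d(\mathcal U,\mathcal O)+2\ell(\kappa-6). \tag{6.3}$$

Thus $\pi^\pm$ are coarsely Lipschitz, and they vary by a uniformly bounded amount on each ball disjoint from $\mathcal O$. Points inside edges change (6.3) only by a bounded error. Hence $\mathcal O$ is contracting.

### The WPD property

We claim that

$$\pi^-(\mathcal U)<0<\pi^-(\mathcal V)\ \Longrightarrow\ \mathcal U_0=\mathcal U[j]\cap\mathcal V[k]\ \text{ for some }j,k. \tag{6.4}$$

Shift so that $\delta(\mathcal U,\mathcal U_0)=\delta(\mathcal V,\mathcal U_0)=0$. Then $\mathcal U_0\subset\mathcal U\cap\mathcal V$. The sets $\beta(Y_{\mathcal U})=I\setminus I_t$ and $\beta(Y_{\mathcal V})=I\setminus I_s$ cover $I$. For nonzero $X\in\mathcal U\cap\mathcal V$, the set $\tau(X)$ meets one of them, and (6.1) gives $\sup X\le0$. This proves (6.4).

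Fix $D$ and take $n$ large. Suppose $g$ moves both $\mathcal U_{-n}$ and $\mathcal U_n$ by at most $D$. By (6.3),

$$\pi^-(g\mathcal U_{-n})<0<\pi^-(g\mathcal U_n).$$

By (6.4), $g^{-1}\mathcal U_0=\mathcal U_{-n}[j]\cap\mathcal U_n[k]$ for some $j,k$. Up to shift there are only finitely many such intersections, since one term contains the other when $|j-k|$ is large. The stabiliser of $\mathcal U_0$ is trivial, so there are only finitely many $g$. Hence $\gamma$ is WPD.

**Proof of Theorem C.** The group $A$ is not virtually cyclic, because the infinite cyclic subgroups $\langle s\rangle$ and $\langle t\rangle$ intersect trivially. The criterion shows that it is acylindrically hyperbolic. It has no nontrivial finite normal subgroup by Corollary 5.4.

A countable acylindrically hyperbolic group with no nontrivial finite normal subgroup has a simple reduced C\*-algebra with a unique tracial state [DGO, Theorem 2.35; Os]. Both properties pass to minimal tensor products. So they hold for every Artin group with no spherical irreducible factor.

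Conversely, a spherical factor has infinite centre [BS, Del]. A nontrivial amenable normal subgroup rules out both simplicity and uniqueness of the trace [dlH]. ∎
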